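\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[headings]{fullpage}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Var}{\operatorname{Var}}
\renewcommand{\Re}{\operatorname{Re}}
\newcommand{\fH}{\mathfrak{H}}
\newcommand{\fK}{\mathfrak{K}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cc}{\mathsf{c}}
\newcommand{\sn}{\mathsf{s}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\wh}{\widehat}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\title[Sharp Hilbert--Schmidt estimates, uniformly in the order]{Sharp Hilbert--Schmidt estimates for fermionic reduced density matrices, uniformly in the order}
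\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that, once $N$ exceeds an absolute constant, Slater determinants are the only maximisers of the Hilbert--Schmidt norm of the $k$-particle reduced density matrix of $N$ fermions, for every $1\le k\le N-1$. This settles the conjecture of Carlen--Lieb--Reuvers and Reuvers for all but finitely many pairs $(N,k)$, in every dimension and including macroscopic bipartitions such as $k=N/2$. The sharp lower bounds on the von Neumann and $2$-R\'enyi entropies follow in the same range, and they hold for all $N$ and $k$ up to a universal additive constant.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Consider $N$ fermions with a separable one-particle space $\fH$, in a normalised state $\Psi\in\fH^{\wedge N}$. The $k$-particle reduced density matrix is
\[
\Gamma^{(k)}_\Psi=\binom Nk\Tr_{k+1\to N}|\Psi\ra\la\Psi| .
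\]
For a Slater determinant it is a projection of rank $\binom Nk$. The Pauli principle gives $\Gamma^{(1)}_\Psi\le1$, but pairing can produce eigenvalues of $\Gamma_\Psi^{(k)}$ of order $N^{\lfloor k/2\rfloor}$ \cite{Yang,Bell}. Carlen, Lieb and Reuvers \cite[Conjecture 2.5]{CLR} for $k=2$, and Reuvers \cite[Conjecture 5.10]{R18} in general, conjectured that nevertheless
\begin{equation}\label{conj}
\big\|\Gamma^{(k)}_\Psi\big\|_{\mathrm{HS}}^2\le\binom Nk .
\end{equation}
This says that Slater determinants have the least entanglement between $k$ particles and the others. See \cite{HZS,Lemm} for this notion of entanglement.

Christiansen \cite{Chr} proved $\|\Gamma^{(2)}_\Psi\|_{\mathrm{HS}}\le\sqrt5N/2$, and Visconti \cite{Vis} proved $\|\Gamma^{(k)}_\Psi\|_{\mathrm{HS}}\le C_kN^{k/2}$. These bounds identify the power of $N$ when $k$ is fixed. Also for fixed order, Reuvers \cite{R26} recently proved a de Finetti theorem for fermion pairs and found the leading term of the largest possible eigenvalue. Related bounds for Majorana monomials of fixed degree appear in \cite{HO,ACKK}. The analogue of \eqref{conj} for the R\'enyi entropy of order $1/2$, which is a weaker inequality, is proved in \cite{Neg}.

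We prove \eqref{conj} itself, above a threshold for $N$ that does not depend on $k$.

\begin{theorem}\label{main}
There is an absolute constant $N_0$ with the following property. For every $N\ge N_0$, every $1\le k\le N-1$, every separable $\fH$ and every normalised $\Psi\in\fH^{\wedge N}$, the inequality \eqref{conj} holds. Equality holds if and only if $\Psi$ is a Slater determinant.
\end{theorem}

The constant $N_0$ is effective but very large, and we do not prove \eqref{conj} for the finitely many pairs with $N<N_0$. For these we lose a constant factor. Write $S_\alpha(\rho)=(1-\alpha)^{-1}\log\Tr\rho^\alpha$ for the R\'enyi entropy, with $S_1$ the von Neumann entropy.

\begin{corollary}
Let $\rho$ be a pure or mixed state on $\fH^{\wedge N}$, let $\rho_k=\Tr_{k+1\to N}\rho$ and let $0<\alpha\le2$. If $N\ge N_0$, then $S_\alpha(\rho_k)\ge\log\binom Nk$ for all $k$. For all $N$ and $k$, we have $S_\alpha(\rho_k)\ge\log\binom Nk-\log N_0$.
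\end{corollary}

\begin{proof}
We have $S_\alpha\ge S_2$, and $\Tr\rho_k^2$ is convex in $\rho$. Apply Theorem~\ref{main}, or \eqref{apriori} below if $N<N_0$.
\end{proof}

The range of $\alpha$ is optimal. Indeed, $\Gamma_\Psi^{(2)}$ can have an eigenvalue arbitrarily close to $N/2$ for even $N$ \cite{Yang}, and $(N/2)^\alpha>\binom N2$ for $\alpha>2$ and $N$ large.

Let us describe the proof. Put $h_j=\binom Nj^{-1}\|\Gamma^{(j)}_\Psi\|_{\mathrm{HS}}^2$. Rotating two copies of $\Psi$ into each other shows that every binomial average of the $h_j$ is at most $1$. Such an average involves about $\sqrt k$ values of $j$ near $k$, so the difficulty is to exclude a spike at $j=k$. Our main estimate, Proposition~\ref{decay}, does this by bounding a Fourier transform in $j$. From a large Fourier coefficient we construct a vector whose moments of some low order are large, although all quadratic observables are small. This is incompatible with a factorisation property of low-order moments, Proposition~\ref{fact}. Once spikes are excluded, the Euler--Lagrange equation forces a maximiser to be close to a Slater determinant, and a local argument concludes.

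Several ingredients have precedents. Rotations of copies are used to test fermionic Gaussianity in \cite{LB,CSG}. Estimating an odd operator through an anticommutator goes back to \cite{Bell} and is central in \cite{Chr}. Proposition~\ref{fact} is a de Finetti-type statement in the spirit of \cite{R26}. We need it in Hilbert--Schmidt norm, for growing orders and with a relative error, and we prove it by conditioning on measurements, an idea familiar from \cite{BH}. Lemma~\ref{nocond} borrows the device in Rosenblum's proof of the Fuglede--Putnam theorem \cite{Ros}.

\section{Notation and preliminaries}

Throughout, $c$ and $C$ are positive absolute constants, $N$ is sufficiently large and $\ell=\log N$. Schatten norms are denoted by $\|\cdot\|_p$, and $\la G\ra_\phi=\la\phi,G\phi\ra$. We take $\fH=\mathbb C^d$ until the end of Section~\ref{concl}. No constant depends on $d$. Lemmas~\ref{elem} and~\ref{cheb} are proved in Appendix~\ref{app}.

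\subsection{Fock space and normal ordering}

The Fock space $\cF(\fH)$ is the exterior algebra, with orthonormal basis $e_I=e_{i_1}\wedge\dots\wedge e_{i_r}$, $i_1<\dots<i_r$. We write $a_I^*$ for the operator $e_I\wedge\,$, $a_I$ for its adjoint and $\cN$ for the number operator. The map induced on $\cF(\fH)$ by a one-particle operator $g$ is $\Lambda(g)$. A sequence $(g_i)$ is regarded as a diagonal operator.

Set $\psi(I,L)=\la e_I\wedge e_L,\psi\ra$. For $\psi\in\fH^{\wedge n}$, let $M_j(\psi)$ be the matrix $(\psi(I,L))_{|I|=j}$. Then $\Gamma^{(j)}_\psi=M_j(\psi)M_j(\psi)^*$ and
\[
h_j(\psi):=\binom nj^{-1}\|M_j(\psi)\|_4^4=h_{n-j}(\psi).
\]

Let $\fK=\fH\oplus\overline\fH$, with basis $e_\mu$, $\mu\in\{1,\dots,d,\bar1,\dots,\bar d\}$. Elements of $\cF(\fK)$ are called \emph{forms}. We write $\partial_\mu$ and $\partial_S$ for the annihilation operators on forms, so that $\sum_{|S|=r}\|\partial_SX\|^2=\binom qr\|X\|^2$ in degree $q$. We identify an operator $X$ on $\cF(\fH)$ with a form, and define its normal-ordered quantisation, by
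\[
X\leftrightarrow\sum_{I,J}X_{IJ}\,e_I\wedge e_{\bar j_r}\wedge\dots\wedge e_{\bar j_1},\qquad
\wh X=\sum_{I,J}X_{IJ}\,a_I^*a_J .
\]
The norm of the form is $\|X\|_2$. We have $\wh{X^*}=\wh X^*$, $\wh{e_i\wedge X}=a_i^*\wh X$ and $\wh{X\wedge e_{\bar i}}=\wh Xa_i$. For $X$ of degree $q\le n$ and $n\ge6$, the Cauchy--Schwarz inequality gives
\begin{equation}\label{triv}
\|\wh X\one(\cN\le2n)\|\le\sqrt{q+1}\,(3n)^{q/2}\|X\|\le n^q\|X\| .
\end{equation}

For normalised $\phi\in\cF(\fH)$, the \emph{moment} $m_q(\phi)$ is the form of degree $q$ with $\la m_q(\phi),X\ra=\la\wh X\ra_\phi$ for all $X$ of degree $q$. The component of $m_{2j}(\Psi)$ with $j$ barred and $j$ unbarred indices is $\Gamma^{(j)}_\Psi$. The form $m_2(\phi)$ consists of the matrices $\gamma_{ij}=\la a_j^*a_i\ra_\phi$ and $\alpha_{ij}=\la a_ja_i\ra_\phi$, which satisfy $\gamma^2+\alpha\alpha^*\le\gamma$ \cite{BLS}. Hence
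\begin{equation}\label{m2}
\|m_2(\phi)\|^2=\|\gamma\|_2^2+\|\alpha\|_2^2\le\la\cN\ra_\phi .
\end{equation}
Yang's bound $\Gamma^{(2)}\le j$ for $2j$ particles \cite{Yang} reads
\begin{equation}\label{yang}
\|\omega\wedge Y\|\le\sqrt j\,\|\omega\|\|Y\|\qquad(\deg\omega=2,\ \deg Y=2j-2).
\end{equation}

A \emph{pair operator} is an operator $\sum_i\lambda_ia_{2i}a_{2i-1}$, and an \emph{occupation operator} is an operator $\sum_i\lambda_ia_i^*a_i$. In both cases the orthonormal basis is arbitrary, $\lambda_i\ge0$ and $\sum_i\lambda_i^2\le1$. By Youla's normal form \cite{You}, every $\sum_{i<j}\beta_{ij}a_ja_i$ with $\sum|\beta_{ij}|^2\le1$ is a pair operator.

For a Slater determinant $\Omega=e_1\wedge\dots\wedge e_N$, we count particles and holes by
\[
\cR_\Omega=\sum_{i\le N}a_ia_i^*+\sum_{i>N}a_i^*a_i .
\]

\begin{lemma}\label{elem}
\textup{(a)} Let $X,Y$ be forms of parities $p,q$, and let $S\mapsto\bar S$ exchange barred and unbarred indices. Then
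\begin{equation}\label{wick}
\wh Y\wh X-(-1)^{pq}\wh X\wh Y=\sum_{S\ne\emptyset}\pm\,\wh{\partial_SX}\,\wh{\partial_{\bar S}Y}.
\end{equation}
In particular, every odd form $Z$ satisfies
\begin{equation}\label{odd}
\|\wh Z\phi\|^2+\|\wh Z^*\phi\|^2\le\sum_{S\ne\emptyset}\|\wh{\partial_SZ}\,\phi\|^2 .
\end{equation}

\textup{(b)} Let $E_i$ be contractions with $E_i^2=0$, such that $E_i$ commutes with $E_j$ and $E_j^*$ for $i\ne j$. Then $E=\sum_i\sigma_iE_i$ satisfies $\|e^{-E^*}e^E\|\le\exp(3\sum_i|\sigma_i|^2)$.

\textup{(c)} Let $\phi$ be normalised, with one-particle matrix $\gamma$. If $\Omega$ is built from eigenvectors of $\gamma$ for its $N$ largest eigenvalues, then $\la\cR_\Omega\ra_\phi\le4\Tr\gamma(1-\gamma)+|\Tr\gamma-N|$.
\end{lemma}

\subsection{Rotating two copies}

On $\cF(\fH\oplus\fH)$, denote the operators of the two copies by $a_i$ and $b_i$. We write $\psi\otimes\psi'$ for the wedge product of $\psi$ in the first copy and $\psi'$ in the second. Given $x_i\in[0,1]$, set $\sn_i=\sqrt{x_i}$ and $\cc_i=\sqrt{1-x_i}$, and let $U_x$ be the unitary induced by
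\[
a_i^*\mapsto\cc_ia_i^*+\sn_ib_i^*,\qquad b_i^*\mapsto-\sn_ia_i^*+\cc_ib_i^* .
\]
Write $\sn_I=\prod_{i\in I}\sn_i$, and similarly $\cc_L$. Let $A_x(\psi)$ be the operator on $\cF(\fH)$ with entries $(\sn_I\cc_L)^{1/2}\psi(I,L)$. A number $x$ stands for the constant sequence. In that case $A_x(\psi)A_x(\psi')^*$ does not depend on the basis.

\begin{lemma}\label{two}
If $\psi_1,\psi_2$ are both even or both odd, then
\[
\la\psi_2\otimes\psi_4,U_x\,\psi_1\otimes\psi_3\ra=\Tr A_x(\psi_1)A_x(\psi_2)^*A_x(\psi_3)A_x(\psi_4)^* .
\]
In particular, $\|A_x(\psi)\|_4\le\|\psi\|$ whenever $\psi$ is even or odd.
\end{lemma}

\begin{proof}
The vector $U_x\psi_1\otimes\psi_3$ is created from the vacuum by
\[
\sum_{I,L,J,M}(-1)^{|J|}\sn_I\cc_L\sn_J\cc_M\,\psi_1(I,L)\psi_3(J,M)\,b_I^*a_L^*a_J^*b_M^* .
\]
Only terms with $|I|\equiv|J|$ modulo $2$ contribute, and for these $b_I^*a_L^*a_J^*=(-1)^{|J|}a_J^*a_L^*b_I^*$. The inner product then supplies the factor $\overline{\psi_2(J,L)\psi_4(I,M)}$.
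\end{proof}

Define $F_\psi(x)=\|A_x(\psi)\|_4^4$ and $b_{n,j}(x)=\binom njx^j(1-x)^{n-j}$. For normalised $\psi\in\fH^{\wedge n}$,
\begin{equation}\label{apriori}
F_\psi(x)=F_\psi(1-x)=\sum_jb_{n,j}(x)h_j(\psi)\le1,\qquad h_j(\psi)\le\min\{n+1,C\sqrt{j+1}\}.
\end{equation}
The second bound follows from the first with $x=j/n$.

The group $SU(2)$ acts on the two copies. Let $\Pi_J$ be the projection onto spin $J$. For $\psi,\psi'\in\fH^{\wedge N}$ the vector $\psi\otimes\psi'$ has weight zero, and the weight-zero matrix element of a rotation is a Legendre polynomial $P_J$. Thus
\begin{equation}\label{leg}
\sum_jx^j(1-x)^{N-j}\Tr\Gamma^{(j)}_\psi\Gamma^{(j)}_{\psi'}
=\la\psi\otimes\psi',U_x\psi\otimes\psi'\ra
=\sum_{J=0}^N\|\Pi_J\psi\otimes\psi'\|^2P_J(1-2x).
\end{equation}
For normalised $\Psi$, the numbers $p_J=\|\Pi_J\Psi\otimes\Psi\|^2$ sum to one. Comparing coefficients gives
\begin{equation}\label{hahn}
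h_k(\Psi)=\sum_Jp_Jq_J(k),\qquad q_J(k)=\sum_i(-1)^i\binom Ji\binom{J+i}i\binom ki\Big/\binom Ni .
\end{equation}
The $q_J$ are the discrete Chebyshev polynomials.

\begin{lemma}\label{cheb}
Let $1\le k\le N/2$. Then $q_J(k)^2\le1-N^{-2}$ if $0<J(J+1)\le N$, and $q_J(k)^2\le(N+1)e^{4J^2/N}$ if $J\le N/2$.
\end{lemma}

\section{Factorisation of low-order moments}

Let $\xi\in\fH^{\wedge n}$ be normalised. We denote by $\cV_D=\cV_D(\xi)$ the set of vectors $P\xi$ of norm at most one, where $P$ is a polynomial of degree at most $D$ in the $a_i,a_i^*$ with $\|P\one(\cN\le n)\|\le n^{2D}$. We always have $D\le n$, so \eqref{triv} controls the effect of applying a further operator.

\begin{proposition}\label{fact}
Let $R$ be a sufficiently large integer, $n\ge R^{70}$ and $K\ge\sqrt n/2$. Assume that $\|m_2(\phi)\|\le K$ for all normalised $\phi\in\cV_{R^{60}}$, and set $w_j=K^j/\sqrt{j!}$. Let $1\le j\le R/2$, and let $X=X^*$ be a normalised form of degree $2j$. Then there is a normalised $\phi\in\cV_{R^{60}}$ such that
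\begin{equation}\label{facteq}
\la\wh X\ra_\xi\le\Re\Big\la\frac{m_2(\phi)^{\wedge j}}{j!},X\Big\ra+\frac{w_j}R\le2w_j .
\end{equation}
\end{proposition}

\begin{proof}
The second inequality follows from \eqref{yang}. Note that $K\ge R^{34}$ and $1\le w_{i-1}\le\sqrt R\,w_i/K$ for $i\le R$.

We shall use the following polarisation. If $|\la G\ra_\phi|\le w$ for all normalised $\phi\in\cV_{D+1}$, then $|\la\phi',G\phi\ra|\le25w$ for all $\phi,\phi'\in\cV_D$. To see this, test on $3\xi+z\phi+z'\phi'$ with $|z|=|z'|=1$, whose norm lies in $[1,5]$, and take a Fourier coefficient in $(z,z')$.

Set $D_j=(R-j)R^{59}$. We prove \eqref{facteq} by induction, along with
\begin{equation}\label{hyp}
\|\wh Y\phi\|\le R\,w_{\lfloor r/2\rfloor}\|Y\|\qquad(\deg Y=r<2j,\ \phi\in\cV_{D_j}).
\end{equation}
This is clear for $j=1$. Assume it for some $j$.

\emph{Step 1: small variances imply factorisation.} Let $\phi\in\cV_{D_j}$ be normalised, and write $m_q=m_q(\phi)$. Let $v_i$ be the maximum of $\|(\wh Y-\la\wh Y\ra_\phi)\phi\|/w_i$ over normalised $Y$ of degree $2i$. Fix $2\le i\le j$ and such a $Y$. Put
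\[
c_{\mu\nu}=\la\wh{\partial_\nu\partial_\mu Y}\ra_\phi,\qquad Z_\mu=\partial_\mu Y-\sum_\nu c_{\mu\nu}e_\nu .
\]
Euler's identity gives $2iY=\sum_\mu e_\mu\wedge Z_\mu+\sum_{\mu,\nu}c_{\mu\nu}e_\mu\wedge e_\nu$. Taking expectations,
\[
2\la i\,m_{2i}-m_2\wedge m_{2i-2},Y\ra=\sum_{p=1}^d\Big(\la a_p\phi,\wh Z_p\phi\ra-\la\wh Z_{\bar p}^*\phi,a_p\phi\ra\Big).
\]
Since $\la\cN\ra_\phi\le2n$, the Cauchy--Schwarz inequality and \eqref{odd} bound the right-hand side by $2\sqrt{n\Sigma}$, where
\[
\Sigma=\sum_\mu\sum_{S\ne\emptyset}\|\wh{\partial_SZ_\mu}\phi\|^2
\le R^2v_{i-1}^2w_{i-1}^2+\sum_{r=3}^{2i}R^{r+2}w_{\lfloor i-r/2\rfloor}^2
\le\big(Rv_{i-1}w_{i-1}+2R^3w_{i-2}\big)^2 .
\]
By \eqref{yang}, the errors $\epsilon_i=\|m_{2i}-m_2^{\wedge i}/i!\|/w_i$ therefore satisfy $\epsilon_i\le\epsilon_{i-1}+2Rv_{i-1}+4R^3/K$. Since $\epsilon_1=0$,
\begin{equation}\label{stein}
\epsilon_j\le R^2\max_{i<j}v_i+R^{-2}.
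\end{equation}
As $v_i\le R$ for $i<j$, this already gives $\|m_{2j}\|\le2R^3w_j$. By polarisation and \eqref{hyp},
\begin{equation}\label{rough}
|\la\phi',\wh Y\phi\ra|\le R^4w_i\|Y\|\qquad(\deg Y=2i\le2j,\ \phi,\phi'\in\cV_{D_j-1}).
\end{equation}
For the same vectors and normalised $Y,Y'$ of degrees $2i,2l\in[2,2j]$, \eqref{wick} and \eqref{hyp} give
\begin{equation}\label{comm}
|\la\phi',[\wh Y,\wh{Y'}]\phi\ra|\le CR^4w_{i-1}w_{l-1}\le w_iw_l/K .
\end{equation}

\emph{Step 2: making the variances small.} Start from a normalised $\phi=\phi_0\in\cV_{D_j-R^{58}}$, and consider
\[
\Phi(\phi)=\frac{\la\wh X\ra_\phi}{w_j}+R^{-5}\sum_{1\le i<j}\frac{\|m_{2i}(\phi)\|^2}{w_i^2}.
\]
The first term is bounded by $2R^3$ in modulus, and the second lies in $[0,R^{-2}]$.

Suppose that $v_i>R^{-4}$ for some $i<j$. Then there is a Hermitian $O=\wh Y/w_i$ with $\deg Y=2i$, $\|Y\|\le1$ and $\Var_\phi O\ge R^{-8}/4$. Let $t=R^{-15}$ and $T_\pm=1\pm tO-t^2O^2/2$. Let $\phi_\pm$ be the normalisations of $T_\pm\phi$, and let $\pi_\pm=\frac12+O(tR)$ be the probabilities proportional to $\|T_\pm\phi\|^2$. We apply the identity
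\[
\tfrac12\sum_\pm T_\pm GT_\pm=G-\tfrac{t^2}2[O,[O,G]]+\tfrac{t^4}4O^2GO^2 .
\]
If $\phi\in\cV_D$, then $(O/R)^p\phi\in\cV_{D+pR}$ for $p\le3$. So \eqref{rough} and \eqref{comm} yield
\[
\Big\|\sum_\pm\pi_\pm m_{2l}(\phi_\pm)-m_{2l}(\phi)\Big\|\le C(t^2R/K+t^4R^8)w_l\le CR^{-52}w_l\qquad(l\le j).
\]
On the other hand, $\la O\ra_{\phi_\pm}=\la O\ra_\phi\pm2t\Var_\phi O$ up to an error at most $Ct^2R^3$. Hence $\|m_{2i}(\phi_+)-m_{2i}(\phi_-)\|\ge R^{-23}w_i/2$. The identity
\[
\pi_+\|u_+\|^2+\pi_-\|u_-\|^2=\|\pi_+u_++\pi_-u_-\|^2+\pi_+\pi_-\|u_+-u_-\|^2
\]
now shows that $\sum_\pm\pi_\pm\Phi(\phi_\pm)\ge\Phi(\phi)+cR^{-51}$.

Replace $\phi$ by the better of $\phi_\pm$ and repeat. Each step raises $D$ by at most $2R$, and there are at most $CR^{54}$ steps, so all vectors used stay in $\cV_{D_j-1}$. At the end $v_i\le R^{-4}$ for all $i<j$, and $\la\wh X\ra_{\phi_0}\le\la\wh X\ra_\phi+R^{-2}w_j$. By \eqref{stein}, this proves \eqref{facteq} with $\phi_0$ in place of $\xi$.

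\emph{Step 3: closing the induction.} Suppose $j+1\le R/2$, and let $\phi\in\cV_{D_{j+1}}$. Step 2 and polarisation give $\|\wh X\phi\|\le50w_j$: if $\|\wh X\phi\|\ge1$, take $\phi'=\wh X\phi/\|\wh X\phi\|$. Hence $\|\wh Y\phi\|\le100w_j\|Y\|$ for every $Y$ of degree $2j$. For normalised $Y$ of degree $2j+1$, \eqref{odd} and \eqref{hyp} then give
\[
\|\wh Y\phi\|^2\le10^4Rw_j^2+CR^5w_{j-1}^2\le R^2w_j^2 .
\]
This is \eqref{hyp} for $j+1$.
\end{proof}

\begin{corollary}\label{low}
Let $R$ be a sufficiently large integer, $N\ge R^{70}$, $D=R^{60}$ and $1\le j\le R/2$. For every normalised $\Psi\in\fH^{\wedge N}$ there are a Slater determinant $\Omega\in\fH^{\wedge N}$, a normalised $\phi\in\cV_D(\Psi)$ and $\eta\in[0,1]$ such that
\begin{equation}\label{low1}
\la\cR_\Omega\ra_\phi\le8\eta N+D,\qquad h_j(\Psi)\le C(j\eta)^{-1/2}+C/R .
\end{equation}
If $h_j(\Psi)\ge1-1/R$, then also
\begin{equation}\label{low2}
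\|\Gamma^{(j)}_\Psi-\Gamma^{(j)}_\Omega\|_2\le CjR^{-1/2}\binom Nj^{1/2}.
\end{equation}
\end{corollary}

\begin{proof}
By \eqref{m2}, Proposition~\ref{fact} applies with $K^2=N+D$ and $X=\Gamma^{(j)}_\Psi/\|\Gamma^{(j)}_\Psi\|_2$. Here $w_j^2=\binom Nj(1+O(1/R))$. Let $\gamma,\alpha$ be the matrices of the resulting $\phi$, and put $\eta=1-\|\gamma\|_2^2/K^2$. Then $\|\alpha\|_2^2\le\Tr\gamma(1-\gamma)\le\eta K^2$. Lemma~\ref{elem}(c) provides $\Omega$ and the first bound.

Let $\omega_\theta=m_2(e^{i\theta\cN/2}\phi)$. The average $G=\frac1{2\pi}\int_0^{2\pi}\omega_\theta^{\wedge j}/j!\,d\theta$ is the component of $\omega_0^{\wedge j}/j!$ with $j$ barred indices. Therefore
\begin{equation}\label{hG}
h_j(\Psi)^{1/2}\le\Re\la G/w_j,X\ra+C/R .
\end{equation}
Take $\omega=\omega_\theta$ and $\omega'=\omega_{\theta'}$. Their antisymmetric coefficient matrices have operator norm at most $2$. So $[(\omega\wedge)^*,\omega'\wedge]-\la\omega,\omega'\ra$ is a one-body operator, of norm at most $8j$ on forms of degree at most $2j$. By \eqref{yang}, the numbers $s_j=\la\omega^{\wedge j},\omega'^{\wedge j}\ra/(j!K^{2j})$ thus satisfy $s_j=s_1s_{j-1}+O(j/N)$. Moreover, $K^2s_1=\|\gamma\|_2^2+\|\alpha\|_2^2\cos(\theta-\theta')$. It follows that
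\[
\frac{\|G\|^2}{w_j^2}\le\frac1{2\pi}\int_0^{2\pi}\big(1-\eta+\eta|\cos\theta|\big)^jd\theta+\frac{Cj^2}N
\le\min\Big\{1-\frac\eta3,\frac C{\sqrt{j\eta}}\Big\}+\frac CR .
\]
With \eqref{hG}, this proves \eqref{low1}.

If $h_j(\Psi)\ge1-1/R$, the same two inequalities show that $\eta$, $|h_j(\Psi)-1|$ and $\|X-G/w_j\|^2$ are at most $C/R$. The form $\omega_*=\Gamma^{(1)}_\Omega$ satisfies $\omega_*^{\wedge j}/j!=\Gamma^{(j)}_\Omega$ and
\[
\|\omega_0-\omega_*\|^2\le\la\cR_\Omega\ra_\phi+\|\alpha\|_2^2\le CN/R .
\]
Telescoping and \eqref{yang} give $\|G-\Gamma^{(j)}_\Omega\|\le CjR^{-1/2}w_j$, which proves \eqref{low2}.
\end{proof}

\section{Main estimate}

The following proposition shows that the sequence $h_j$ has no narrow spike. Frequencies near $\pi$ have to be excluded, because for pairing states $h_j$ depends on the parity of $j$.

\begin{proposition}\label{decay}
Let $\Psi\in\fH^{\wedge N}$ be normalised, $1\le k\le N/2$ and $x=k/N$. Then
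\begin{equation}\label{fourier}
\Big|\sum_je^{ij\varphi}b_{N,j}(x)h_j(\Psi)\Big|\le\frac1N\qquad\text{whenever }|\sin\varphi|\ge\frac{\ell^{250}}{\sqrt k}.
\end{equation}
Consequently,
\begin{equation}\label{nospike}
h_k(\Psi)\le C\ell^{250}F_\Psi(k/N)+CN^{-1/2}.
\end{equation}
\end{proposition}

\subsection{Changing the angle}

Proposition~\ref{fact} only concerns low orders. We reach them from an arbitrary order with the next lemma.

\begin{lemma}\label{angle}
Let $\xi\in\fH^{\wedge n}$ be normalised and $0<x<1$.

\textup{(a)} For every integer $p\ge1$, we have $F_\xi(x^p)\ge F_\xi(x)^{2p}$.

\textup{(b)} The operator $Y=A_x(\xi)A_x(\xi)^*$, regarded as an even vector of $\cF(\fK)$, satisfies $F_Y\big(\frac1{2-x}\big)\ge F_\xi(x)^8$.
\end{lemma}

\begin{proof}
A real orthogonal $m\times m$ matrix $g$ acts on $m$ copies of $\fH$. Put $f(g)=\la\xi^{\otimes m},\Lambda(g)\xi^{\otimes m}\ra$. This number is unchanged if we relabel the copies or add an identity block. We claim that every principal submatrix $M$ of $g$ satisfies
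\begin{equation}\label{refl}
|f(g)|^2\le f(\widetilde M),\qquad
\widetilde M=\begin{pmatrix}M&-(1-MM^T)^{1/2}\\(1-M^TM)^{1/2}&M^T\end{pmatrix}.
\end{equation}
After adding an identity block to $M$ or to its complement, we may assume that $M$ is the upper left block and has size $m/2$. The cosine--sine decomposition gives
\[
g=(k_1\oplus k_2)\begin{pmatrix}\cc&-\sn\\\sn&\cc\end{pmatrix}(k_3\oplus k_4)
\]
with orthogonal $k_i$ and nonnegative diagonal $\cc,\sn$. Apply Lemma~\ref{two} on $\fH^{\oplus m/2}$, with $U$ and $A$ given by the middle factor, $\psi_1=\Lambda(k_3)\xi^{\otimes m/2}$ and $\psi_2=\Lambda(k_1^T)\xi^{\otimes m/2}$. H\"older's inequality gives
\[
|f(g)|^2\le\|A(\psi_1)A(\psi_2)^*\|_2^2=\la\psi_2\otimes\psi_1,U\psi_1\otimes\psi_2\ra=f(\widetilde M),
\]
as claimed.

Now take copies $0,\dots,p$. Let $g_p$ rotate copy $0$ successively with copies $1,\dots,p$, each time with $\sn=\sqrt x$ and $\cc=\sqrt{1-x}$. By Lemma~\ref{two}, the operator $W$ on $\fH^{\wedge n}$ defined by $\la\psi',W\psi\ra=\la\psi'\otimes\xi,U_x\psi\otimes\xi\ra$ is nonnegative. Each of the copies $1,\dots,p$ is used only once, so Jensen's inequality gives
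\[
f(g_p)=\la\xi,W^p\xi\ra\ge F_\xi(x)^p .
\]
The $(0,0)$ entry of $g_p$ is $\cc^p$, and \eqref{refl} yields $F_\xi(1-(1-x)^p)\ge F_\xi(x)^{2p}$. By the symmetry in \eqref{apriori}, this is (a).

For (b), the block of $g_2$ on the copies $1,2$ is $M=\left(\begin{smallmatrix}\cc&0\\-\sn^2&\cc\end{smallmatrix}\right)$. We have $1-MM^T=uu^T$ and $1-M^TM=vv^T$, with $u=(\sn,\cc\sn)^T$ and $v=(\cc\sn,\sn)^T$. Both square roots thus have off-diagonal entry $\cc\tau$, where $\tau=\sn/\sqrt{1+\cc^2}$. The principal submatrix of $\widetilde M$ on the indices $1,4$ is therefore
\[
M'=\begin{pmatrix}\cc&-\cc\tau\\\cc\tau&\cc\end{pmatrix},\qquad1-M'M'^T=1-M'^TM'=\tau^2 .
\]
Two applications of \eqref{refl} give $f(\widetilde{M'})\ge F_\xi(x)^8$. With the indices in the order $1,4,2,3$,
\[
\widetilde{M'}=(1\oplus r)\begin{pmatrix}\cc&-\sn\\\sn&\cc\end{pmatrix}(1\oplus r^T),\qquad
r=\frac1{\sqrt{1+\cc^2}}\begin{pmatrix}\cc&-1\\1&\cc\end{pmatrix}.
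\]
By Lemma~\ref{two}, $f(\widetilde{M'})=\Tr Z\Lambda(r)Z\Lambda(r)^*$ with $Z=A_x(\xi\otimes\xi)A_x(\xi\otimes\xi)^*$. As a form, $Z$ equals $Y\otimes Y$; no signs arise because $Y$ conserves the particle number. Since $r$ is real, conjugation by $\Lambda(r)$ acts on forms as the rotation $U_{1/(2-x)}$ of two copies of $\fK$. This proves (b).
\end{proof}

\subsection{Absence of condensates}

Fix $0<x\le1/2$ and $\varphi$ with $\sin\varphi\ne0$. Write $A=A_x(\Psi)$, and define $\xi$ by
\begin{equation}\label{xi}
\la\xi,\psi\ra=\Tr e^{i\varphi\cN}A_x(\psi)A^*AA^*\qquad(\psi\in\cF(\fH)).
\end{equation}
Counting particles shows that $\xi\in\fH^{\wedge N}$. The sum in \eqref{fourier} equals $\la\xi,\Psi\ra$. The phase in \eqref{xi} forces all quadratic observables to be small on $\xi$.

\begin{lemma}\label{nocond}
For every pair or occupation operator $Q$ and $0\le t\le c\sqrt x|\sin\varphi|$, we have $\|e^{tQ}\xi\|\le C$.
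\end{lemma}

We first record some identities, working in the basis that defines the operator. They follow by comparing matrix entries. For a pair operator $B$, with $\sn=\sqrt x$ and $\cc=\sqrt{1-x}$,
\begin{equation}\label{idB}
e^{uB}A_x(\psi)e^{vB^*}=A_x(e^{(\sn u+\cc v)B}\psi)\qquad(u,v\in\mathbb C).
\end{equation}
For an occupation operator $Q$ and any sequence $x'$,
\begin{equation}\label{idQ}
A_{x'}(e^{tQ}\psi)=e^{tQ}A_{x'}(\psi)e^{tQ}.
\end{equation}
If $0\le t\le c$ and $x_i'=xe^{4t\lambda_i}\le2/3$, then
\begin{equation}\label{idx}
e^{tQ}A_x(\psi)=A_{x'}(\psi)\Lambda(g),\qquad g_i=\Big(\frac{1-x}{1-x'_i}\Big)^{1/4}\in[1,e^{Cxt\lambda_i}].
\end{equation}
Finally, let $\cE_\sigma$ be the map $Z\mapsto\sum_i\sigma_ia_iZa_i^*$ on Hilbert--Schmidt operators. For $\psi,\psi'\in\fH^{\wedge N}$, any sequences $g,\sigma$ and $x\le x_i'\le2/3$,
\begin{equation}\label{idE}
e^{\cE_\sigma}\big(A_{x'}(\psi)\Lambda(g)A_x(\psi')^*\big)=A_{x'}(\psi)\Lambda(g+\kappa\sigma)A_x(\psi')^*,
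\end{equation}
where $\kappa_i=\big(\frac{x_i'}{1-x_i'}\frac x{1-x}\big)^{1/4}\in[\sqrt x,2]$. Indeed,
\[
a_iA_{x'}(\psi)=\Big(\frac{x'_i}{1-x'_i}\Big)^{1/4}(-1)^{\cN}A_{x'}(\psi)a_i^*,
\]
and $\Lambda(g)$ is affine in each $g_i$, with derivative $a_i^*\Lambda(g)a_i$.

\begin{proof}[Proof of Lemma~\ref{nocond}]
The idea is to distribute $e^{tQ}$ around the trace so that only almost unitary factors remain.

\emph{Pair operators.} Let $Q=B$, and put $v=t/(\cc(1-e^{2i\varphi}))$ and $u=\cc v/\sn$. Then $|u|,|v|\le1$. Choose
\[
(u_1,v_1)=(-e^{2i\varphi}u,v),\qquad(u_2,v_2)=(u_4,v_4)=(u,-v),\qquad(u_3,v_3)=(-u,v).
\]
Then $\sn u_p+\cc v_p$ equals $t$ for $p=1$ and vanishes otherwise. Insert \eqref{idB} with $(u_p,v_p)$ into the $p$-th factor of \eqref{xi}. Using $e^{i\varphi\cN}B=e^{-2i\varphi}Be^{i\varphi\cN}$, we obtain
\[
\la\xi,e^{tB}\psi\ra=\Tr V_ue^{i\varphi\cN}A_x(\psi)V_{\bar v}A^*V_uAV_{\bar v}A^*,\qquad V_z=e^{\bar zB^*}e^{-zB}.
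\]
For $\psi$ with the parity of $N$, Lemmas~\ref{elem}(b) and~\ref{two} bound this by $C\|\psi\|$. So $\|e^{tB^*}\xi\|\le C$. Since also $\|e^{tB}e^{-tB^*}\|\le C$, the claim follows.

\emph{Occupation operators.} Let $\psi\in\fH^{\wedge N}$. By \eqref{idQ} and \eqref{idx}, $A_x(e^{tQ}\psi)=A_{x'}(\psi)\Lambda(1+\epsilon)$ with $0\le\epsilon_p\le Ct\lambda_p$. Put $\rho_p=\epsilon_p/(\kappa_p\sin\varphi)$, so that $\sum_p\rho_p^2\le C$. Let $\sigma=i\rho$ and $\sigma'=-e^{i\varphi}\sigma$. Then $\Re\kappa_p\sigma'_p=\epsilon_p$, and \eqref{idE} gives
\begin{align*}
A_x(e^{tQ}\psi)A^*&=e^{\cE_{\sigma'}}Z',&Z'&=A_{x'}(\psi)\Lambda(1+i\kappa\rho\cos\varphi)A^*,\\
AA^*&=e^{\cE_\sigma}Z,&Z&=A\,\Lambda(1-i\rho\,\sn/\cc)A^* .
\end{align*}
For real $\beta$ we have $\|\Lambda(1+i\beta)\|\le\exp(\sum\beta_p^2/2)$. Hence $\|Z\|_2\le C$ and $\|Z'\|_2\le C\|\psi\|$. Since $e^{i\varphi\cN}a_p=e^{-i\varphi}a_pe^{i\varphi\cN}$,
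\[
\la\xi,e^{tQ}\psi\ra=\big\la Z,\,e^{\cE_\sigma^*}e^{-\cE_\sigma}(e^{i\varphi\cN}Z')\big\ra_{\mathrm{HS}} .
\]
Lemma~\ref{elem}(b), applied to the maps $Z\mapsto a_pZa_p^*$, bounds this by $C\|\psi\|$.
\end{proof}

\subsection{Proof of Proposition~\ref{decay}}

The bound \eqref{nospike} follows from \eqref{fourier} by Fourier inversion. Indeed, the remaining angles have measure at most $C\ell^{250}/\sqrt k$, the sum is always bounded by $F_\Psi(x)$, and $b_{N,k}(x)\ge c/\sqrt k$.

Suppose that \eqref{fourier} fails. Then $k\ge\ell^{500}$ and $\|\xi\|\ge1/N$. Let $\zeta=\xi/\|\xi\|$ and $Y=A_x(\zeta)A_x(\zeta)^*$.

\emph{Step 1: a vector with a large low-order moment.} H\"older's inequality in \eqref{xi} gives $F_\zeta(x)\ge\|\xi\|^4\ge N^{-4}$. By Lemma~\ref{angle}(b), $\|A_y(Y)\|_4\ge N^{-8}$, where $y=1/(2-x)\in[1/2,2/3]$. So some homogeneous component $Y_n$, of even degree $n\le2N$, satisfies
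\[
1\ge\|Y_n\|\ge\|A_y(Y_n)\|_4\ge N^{-10}.
\]
Since $\|Y_n\|^2=b_{N,n/2}(x)h_{n/2}(\zeta)$, the Chernoff bound and \eqref{apriori} force $n\ge k$. Put $X=Y_n/\|Y_n\|\in\fK^{\wedge n}$. Then $F_X(y)\ge N^{-40}$.

Choose $p\le3\ell$ with $ny^p\in[\ell^3,2\ell^3]$. Lemma~\ref{angle}(a) gives $F_X(y^p)\ge e^{-C\ell^2}$. The terms of $F_X(y^p)$ with $j\notin[\ell^3/2,4\ell^3]$ contribute at most $2(n+1)e^{-\ell^3/8}$. Therefore
\begin{equation}\label{large}
h_j(X)\ge e^{-C\ell^2}\qquad\text{for some }j\in[\ell^3/2,4\ell^3].
\end{equation}

\emph{Step 2: exponential bounds for $X$.} Call an operator on $\cF(\fK)$ a \emph{test operator} if it is of one of two kinds:
\begin{itemize}
\item a pair or occupation operator whose orbitals all lie in $\fH$, or all lie in $\overline\fH$;
\item a pair operator $z\sum_i\lambda_i\partial_{\bar i}\partial_i$ with $|z|=1$, in any orthonormal basis of $\fH$.
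\end{itemize}
Every normalised $\phi\in\cF(\fK)$ satisfies
\begin{equation}\label{test}
\|m_2(\phi)\|\le C\sup_{Q\text{ test}}\Re\la Q\ra_\phi .
\end{equation}
Indeed, the positive matrix $\gamma$ is controlled by its two diagonal blocks. The diagonal blocks of $\alpha$ are covered by Youla's normal form. For its mixed block, write a matrix as a combination of four positive ones.

Let $t=c'|\sin\varphi|$ with a small absolute constant $c'$. We claim that $\|e^{tQ}Y\|\le CN$ for all test operators. Those with orbitals in $\fH$ act on the operator $Y$ by left multiplication. The case of $\overline\fH$ follows from this by $Y=Y^*$. Those of the second kind act as $\cE_{z\lambda}$. Let $B$ be a pair operator and $Q=\sum_i\lambda_ia_i^*a_i$ an occupation operator on $\cF(\fH)$. By \eqref{idQ}, we have $\|A_{x'}(\zeta)\Lambda(g)\|_4\le\|e^{sQ}\zeta\|$ whenever $s\ge0$ and $|g_i|\le e^{s\lambda_i}$. So \eqref{idB}, \eqref{idx} and \eqref{idE} give
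\[
\|e^{tB}Y\|_2\le\|e^{t\sqrt xB}\zeta\|,\qquad
\|e^{tQ}Y\|_2\le\|e^{CxtQ}\zeta\|,\qquad
\|e^{t\cE_{z\lambda}}Y\|_2\le\|e^{2t\sqrt xQ}\zeta\| .
\]
The claim follows from Lemma~\ref{nocond}.

We extract $Y_n$ from $Y$ by averaging over the phase rotations of $\cF(\fK)$. These preserve the class of test operators. Hence $\|e^{tQ}X\|\le CN^{11}$ for every test operator $Q$.

\emph{Step 3: the contradiction.} Let $R=\lceil\ell^4\rceil$ and $D=R^{60}$, and let $\phi=PX\in\cV_D(X)$ be normalised. For a test operator $Q$,
\[
\|e^{tQ}Pe^{-tQ}\one(\cN\le n)\|\le N^{CD}.
\]
If $Q$ is a pair operator, this holds because the commutator series stops after $D$ commutators and $\|Q\one(\cN\le2n)\|\le2n$. If $Q$ is an occupation operator, then $z\mapsto e^{zQ}Pe^{-zQ}\one(\cN\le n)$ has exponential type at most $D$ and constant norm on the imaginary axis, so the Phragm\'en--Lindel\"of principle applies.

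Thus $G(s)=\log\|e^{sQ}\phi\|$ satisfies $G(t)\le CD\ell$. Taking expectations in the normalisation of $e^{sQ}\phi$,
\[
2G''(s)=\Var(Q+Q^*)+\la[Q^*,Q]\ra\ge-1 .
\]
Therefore
\[
\Re\la Q\ra_\phi=G'(0)\le\frac{G(t)}t+\frac t4\le\frac{C\ell^{241}}{|\sin\varphi|}\le C\ell^{-9}\sqrt n .
\]
By \eqref{test}, Proposition~\ref{fact} applies to the state $X$, with one-particle space $\fK$ and $K=\sqrt n/2$. For the $j$ in \eqref{large}, it gives
\[
h_j(X)\le4w_j^2\Big/\binom nj\le8\cdot4^{-j}\le e^{-c\ell^3}.
\]
This contradicts \eqref{large}. \qed

\section{Conclusion of the proof of Theorem~\ref{main}}\label{concl}

By symmetry we may assume $k\le N/2$. Write $x=k/N$. We first extract from \eqref{nospike} a small component near a Slater determinant.

\begin{lemma}\label{seed}
Let $k\ge\ell^{10^6}$, and let $\Psi\in\fH^{\wedge N}$ be normalised with $h_k(\Psi)\ge1/2$. Then some Slater determinant $\Omega$ satisfies $\|\one(\cR_\Omega\le N\ell^{-5})\Psi\|\ge\exp(-\ell^{10^5})$.
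\end{lemma}

\begin{proof}
By \eqref{nospike}, $F_\Psi(x)\ge\delta:=\ell^{-251}$. Bernstein's inequality states that $|P_J(\cos\theta)|\le(J\sin\theta)^{-1/2}$ \cite[Theorem 7.3.3]{Sze}. By \eqref{leg}, the spins $J\le4\delta^{-2}x^{-1/2}$ therefore carry probability at least $\delta/2$.

Let $m=\lfloor N\ell^{-1000}\rfloor$, and consider the probability measure $d\nu=(m+1)(1-u)^mdu$ on $[0,1]$. Rodrigues' formula gives
\[
\int P_J(1-2u)\,d\nu(u)=\prod_{i=1}^J\frac{m+1-i}{m+1+i}\ge\max\Big\{0,1-\frac{J(J+1)}{m+1}\Big\}.
\]
Hence $\int F_\Psi\,d\nu\ge\delta/4$. The set where $Nu\notin[\ell^{700},\ell^{1001}]$ has measure $o(\delta)$, so $F_\Psi(u)\ge\delta/8$ for some $u$ outside it. By the Chernoff bound and \eqref{apriori}, $h_j(\Psi)\ge\delta/16$ for some $j\in[\ell^{699},\ell^{1002}]$.

Apply \eqref{low1} with $R=\lceil\ell^{1003}\rceil$. It gives $\eta\le C/(\delta^2j)\le\ell^{-100}$. By Markov's inequality, the vector $\phi=P\Psi$ satisfies $\|\one(\cR_\Omega\le N\ell^{-5}-D)\phi\|\ge1/2$. Since $P$ changes $\cR_\Omega$ by at most $D$, we obtain $\|\one(\cR_\Omega\le N\ell^{-5})\Psi\|\ge N^{-2D}/2$. Finally, $D\le\ell^{61000}$.
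\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Let $\Psi$ maximise $h_k$ on the unit sphere, with value $\mu\in[1,N+1]$. We show that $\Psi$ is a Slater determinant. Put $M(\psi)=\binom Nk^{-1/4}M_k(\psi)$ and $H_\psi=\binom Nk^{-1}\wh{\Gamma^{(k)}_\psi}$, acting on $\fH^{\wedge N}$. The Euler--Lagrange equation is
\begin{equation}\label{EL}
\mu\la\chi,\Psi\ra=\la\chi,H_\Psi\Psi\ra=\Tr M(\chi)^*M(\Psi)M(\Psi)^*M(\Psi)\qquad(\chi\in\fH^{\wedge N}).
\end{equation}

We need one more identity. Given a Slater determinant $\Omega$, let $V$ be the particle--hole transformation that exchanges $a_i$ and $a_i^*$ for its orbitals. It turns $\cR_\Omega$ into $\cN$. Performed on both copies, it fixes the generator $\sum_i(b_i^*a_i-a_i^*b_i)$ of the rotations $U_u$. Let $\psi,\psi'\in\fH^{\wedge N}$ be normalised eigenvectors of $\cR_\Omega$. Their eigenvalues $r,r'$ are even and at most $2N$, and Lemma~\ref{two} gives the polynomial identity
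\begin{equation}\label{ph}
\sum_ju^j(1-u)^{N-j}\Tr\Gamma^{(j)}_\psi\Gamma^{(j)}_{\psi'}
=\sum_ju^j(1-u)^{(r+r')/2-j}\Tr\Gamma^{(j)}_{V\psi}\Gamma^{(j)}_{V\psi'} .
\end{equation}

\emph{Step 1: concentration.} Let $r_*=N\ell^{-3}$. We claim that, for some Slater determinant $\Omega$, the function $\tau(r)=\|\one(\cR_\Omega>r)\Psi\|$ satisfies
\begin{equation}\label{conc}
\tau(r_*)\le e^{-\ell^2}.
\end{equation}

Suppose first that $k\le\ell^{10^6}$. Take $\Omega$ from \eqref{low2} with $R=\lfloor N^{1/70}\rfloor$. Since $|\la\wh T\ra_\psi|\le\|T\|_2\|\Gamma_\psi^{(k)}\|_2$ for $T$ on $\fH^{\wedge k}$, \eqref{apriori} yields $\|H_\Psi-H_\Omega\|\le N^{-1/150}$. Moreover,
\[
H_\Omega=\binom{N-\cR_\Omega/2}k\Big/\binom Nk\le1-\frac{\cR_\Omega}{2N},
\]
and $H_\Psi$ changes $\cR_\Omega$ by at most $2k$. Projecting $(\mu-H_\Omega)\Psi=(H_\Psi-H_\Omega)\Psi$ onto $\cR_\Omega>r$, we find $\tau(r)\le\frac12\tau(r-2k)$ for $r\ge r_*/2$. Iteration gives \eqref{conc}.

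Suppose next that $k>\ell^{10^6}$. Take $\Omega$ from Lemma~\ref{seed}, and put $\Delta=N\ell^{-5}$. In \eqref{ph}, let $|r-r'|\ge\Delta$ and $u\in\{x,1-x\}$. By \eqref{apriori}, the right-hand side is at most
\[
(2N+1)\sum_j\sqrt{b_{r,j}(u)b_{r',j}(u)}\le CNe^{-ck\ell^{-10}}.
\]
Here we split the sum at $j=u(r+r')/2$, and used the Cauchy--Schwarz and Chernoff inequalities. Keep the term $j=k$ or $j=N-k$ on the left, and sum over eigenspaces. For vectors $\psi,\psi'$ of norm at most one whose $\cR_\Omega$-supports are $\Delta$ apart, we obtain
\begin{equation}\label{sep}
\|M(\psi)^*M(\psi')\|_2+\|M(\psi)M(\psi')^*\|_2\le\varepsilon/3,\qquad\varepsilon=\exp(-\ell^{9\cdot10^5}).
\end{equation}
Write $\Psi_E=\one(\cR_\Omega\in E)\Psi$ for an interval $E$, and let $E^+$ be the $2\Delta$-neighbourhood of $E$. Take $\chi=\Psi_E/\|\Psi_E\|$ in \eqref{EL}. Using \eqref{sep}, restrict the two factors cyclically adjacent to $M(\chi)^*$ to the $\Delta$-neighbourhood of $E$, and then restrict the remaining factor to $E^+$. Since $\|M(\psi)\|_4\le\mu^{1/4}\|\psi\|$, H\"older's inequality gives
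\begin{equation}\label{cube}
\|\Psi_E\|\le\|\Psi_{E^+}\|^3+\varepsilon .
\end{equation}
Let $\tau_i=\tau((2i+1)\Delta)$ and $\sigma_i=(1-\tau_i^2)^{1/2}$. By Lemma~\ref{seed}, $\sigma_i\ge\sigma_0\ge10\varepsilon$. So \eqref{cube} gives $\sigma_{i+1}\ge(0.9\,\sigma_i)^{1/3}$ and $\tau_{i+1}\le\tau_i^3+\varepsilon$. The first recursion yields $\tau_i\le1/2$ after $O(\log\ell)$ steps. The second yields $\tau_i\le2\varepsilon$ after $O(\log\ell)$ further steps. This proves \eqref{conc}.

\emph{Step 2: closeness in norm.} Let $\Psi'$ be the normalisation of $\one(\cR_\Omega\le r_*)\Psi$, and let $p_J$ be its spin distribution. By \eqref{conc}, $h_k(\Psi')\ge1-CNe^{-\ell^2}$.

The traces in \eqref{ph} are nonnegative, and both sides are at most $1$ on $[0,1]$. Comparing the values at $u=-s$ and $u=s/(1+2s)$, we see that the former is at most $(1+2s)^{(r+r')/2}$ for $s>0$. Use \eqref{leg} and sum over the eigenspaces of $\cR_\Omega$. This gives $p_JP_J(1+2s)\le N^2(1+2s)^{r_*}$. On the other hand,
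\[
P_J(1+2s)\ge\sum_i\binom Ji^2s^i\ge\frac{(1+\sqrt s)^{2J}}{J+1}.
\]
Letting $s\to\infty$ shows that $p_J=0$ for $J>r_*$. For $J\le r_*$, the choice $\sqrt s=J/(4r_*)$ gives
\[
p_J\le N^3\exp\Big(-\frac{\ell^3J^2}{8N}\Big).
\]
By Lemma~\ref{cheb}, the terms with $J(J+1)>N$ in \eqref{hahn} contribute at most $e^{-\ell^2}$, and
\[
h_k(\Psi')\le1-\frac{1-p_0}{2N^2}+e^{-\ell^2}.
\]
Thus $1-p_0\le N^{-100}$. For $\gamma=\Gamma^{(1)}_{\Psi'}$, formula \eqref{hahn} with $k=1$ gives
\[
\Tr\gamma(1-\gamma)=\sum_Jp_JJ(J+1)\le N^{-97}.
\]
By Lemma~\ref{elem}(c), $\Psi$ lies within $N^{-40}$ of a Slater determinant.

\emph{Step 3: local maximality.} Choose now a Slater determinant $\Omega$ of maximal overlap with $\Psi$. Then $\Psi$ is proportional to $\Omega+\phi$, with $\phi\perp\Omega$ and $\|\phi\|\le N^{-39}$. By maximality, $\phi$ contains no single excitations, so it is supported in $\cR_\Omega\ge4$.

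Expand $\|M(\Omega)+M(\phi)\|_4^4$. Since $M(\Omega)^*M(\phi)M(\Omega)^*=0$, the linear terms vanish, and so does $\Tr(M(\phi)M(\Omega)^*)^2$. The remaining quadratic terms are
\[
\frac{2\Tr\Gamma^{(k)}_\Omega\Gamma^{(k)}_\phi+2\Tr\Gamma^{(N-k)}_\Omega\Gamma^{(N-k)}_\phi}{\binom Nk}
\le2\,\frac{\binom{N-2}k+\binom{N-2}{N-k}}{\binom Nk}\|\phi\|^2\le\Big(2-\frac4N\Big)\|\phi\|^2 .
\]
The higher-order terms are at most $5(N+1)\|\phi\|^3$. Hence $h_k(\Omega+\phi)<\|\Omega+\phi\|^4$ unless $\phi=0$. As $\mu\ge1$, we conclude that $\Psi$ is a Slater determinant and $\mu=1$.

Finally, let $\fH$ be infinite-dimensional. The inequality \eqref{conj} follows by approximation. A state with equality is then a maximiser, and the three steps apply to it. Indeed, \eqref{low2} and Lemma~\ref{seed} pass to it from sufficiently good finite-dimensional approximations, at the cost of a factor $2$. The identities and norm bounds used above extend by continuity. The maximal overlap in Step 3 is attained, by weak compactness of the unit ball of $\fH$.
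\end{proof}

\appendix

\section{Proofs of the preliminary lemmas}\label{app}

\begin{proof}[Proof of Lemma~\ref{elem}]
(a) By Wick's theorem, $\wh X\wh Y$ is obtained by applying $e^{\mathcal C}$ to the graded tensor product $X\otimes Y$, multiplying the two factors and quantising. Here $\mathcal C=\sum_i\pm\partial_{\bar i}\otimes\partial_i$. The same holds for $(-1)^{pq}\wh Y\wh X$, with $\mathcal C'=\sum_i\pm\partial_i\otimes\partial_{\bar i}$. All these summands commute and square to zero, so
\[
e^{\mathcal C'}=e^{\mathcal C}\prod_\mu(1\pm\partial_\mu\otimes\partial_{\bar\mu}).
\]
Expanding the product gives \eqref{wick}. For \eqref{odd}, take $X=Z^*$ and $Y=Z$, and use $\partial_SZ^*=\pm(\partial_{\bar S}Z)^*$.

(b) The operator is the product of the factors $1+(\sigma_iE_i-\bar\sigma_iE_i^*)-|\sigma_i|^2E_i^*E_i$. The middle term is skew-adjoint. So each factor has norm at most $(1+4|\sigma_i|^2)^{1/2}+|\sigma_i|^2\le1+3|\sigma_i|^2$.

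(c) Let $\gamma_1\ge\gamma_2\ge\dots$ be the eigenvalues, of which $N'$ exceed $1/2$. Let $s=\sum_i\min\{\gamma_i,1-\gamma_i\}\le2\Tr\gamma(1-\gamma)$. Then $|N'-\Tr\gamma|\le s$ and
\[
\la\cR_\Omega\ra_\phi=\sum_{i\le N}(1-\gamma_i)+\sum_{i>N}\gamma_i\le s+|N-N'| .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Lemma~\ref{cheb}]
Write $q=q_J$, $\lambda=J(J+1)$, $\beta_k=(k+1)(N-k)$ and $u_k=\beta_k(q(k+1)-q(k))$, with $u_{-1}=0$. The difference equation and the norm of these Hahn polynomials \cite[Section 9.5]{KLS} are
\[
u_k-u_{k-1}=-\lambda q(k),\qquad\sum_{k=0}^Nq(k)^2=\frac{N+1}{2J+1}\prod_{i=1}^J\frac{N+1+i}{N+1-i}.
\]
For $J\le N/2$, the $i$-th factor is at most $e^{4i/N}$. This proves the second assertion.

The first is a quantitative form of an inequality of Zaremba \cite{Zar}. Let $2\le\lambda\le N$ and $E_k=\beta_kq(k)q(k+1)+u_k^2/\lambda$. The difference equation gives $E_k-E_{k-1}=(N-2k)q(k)^2$. Completing the square in $E_{k-1}=\beta_{k-1}q(k)^2-q(k)u_{k-1}+u_{k-1}^2/\lambda$, we get
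\[
(\beta_{k-1}-\lambda/4)\,q(k)^2\le E_{k-1}=\sum_{i<k}(N-2i)q(i)^2 .
\]
Now $q(0)=1$, $q(1)=1-\lambda/N$ and $\sum_{i<k}(N-2i)=\beta_{k-1}$. This settles $k=1$. For $2\le k\le N/2$, induction shows that the right-hand side is at most $\beta_{k-1}-\lambda/2$. Hence $q(k)^2\le1-\lambda/(4\beta_{k-1})\le1-N^{-2}$.
\end{proof}

\end{document}
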